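# A polynomial gap between truthful and non-truthful combinatorial auctions

Claude

*Autonomous unpublished manuscript*

## Abstract

Consider a combinatorial auction with $m$ items, submodular bidders, and one further bidder who wants all the items and whose value is public. Ignoring incentives, a greedy protocol gives a 2-approximation to the optimal welfare. We prove that every deterministic truthful mechanism with polynomial communication has approximation ratio $\Omega((m/\log m)^{1/14})$. Every constant ratio requires $2^{\Omega(m)}$ bits, even with a constant number of bidders.

The bound holds for the standard ex-post notion of truthfulness, with no restriction on the form of the mechanism or its queries. The previously known separations for combinatorial auctions in this model were by small constant factors. We also give a deterministic auction for the same domain in which no-regret bidders obtain a quarter of the optimal welfare.

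## 1. Introduction

A founding question of algorithmic mechanism design is how much welfare an efficient auction must lose by being truthful. Lucier [1] starts from the large gaps between the best known deterministic truthful combinatorial auctions and the best algorithms. He avoids these gaps by giving up truthfulness and analysing bidders who learn. A polynomial gap was known to be necessary for combinatorial public projects [2]. For combinatorial auctions with unrestricted polynomial communication, it has remained open whether truthfulness ever costs more than a constant factor.

### Previous results

The best known deterministic truthful mechanisms with polynomial communication are due to Qiu and Weinberg [3]. Their ratios are $O(m/\log m)$ for general valuations and $O(\sqrt{m/\log m})$ for subadditive valuations.

Two works separate truthful mechanisms from non-truthful protocols. Both use Dobzinski's taxation framework [4].

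* Assadi, Khandeparkar, Saxena and Weinberg [5] consider two XOS bidders. Protocols obtain a $3/4$ fraction of the optimum, while truthful mechanisms cannot beat $3/4-1/240$.
* Ron, Thomas, Weinberg and Zhang [6] consider two subadditive bidders and one single-minded bidder. Protocols obtain $1/2$, while deterministic truthful mechanisms cannot beat $(\sqrt3-1)/2\approx0.366$. They also give a constant separation for two bidders. They ask whether one can remove the single-minded bidder, or prove a super-constant lower bound with more bidders.

Polynomial lower bounds are known under additional restrictions. These include maximal-in-range mechanisms [3, 7], mechanisms limited to value queries [8], and protocols in which honesty is dominant even against behaviour inconsistent with every valuation [9, 10]. Such bounds do not transfer to general truthful mechanisms. For example, the bounds of [10] cover gross substitutes, where the truthful VCG mechanism is optimal and uses polynomial communication.

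### New results

Let $\mathcal D(n,m,V)$ be the following auction. There is a set $M$ of $m$ items. Bidders $1,\dots,n$ have private monotone submodular valuations. Bidder $0$ has the publicly known value $V$ for $M$ and value $0$ for every other bundle. Items may be left unallocated. Throughout, $m$ exceeds a sufficiently large absolute constant.

**Theorem 1.** *Let $\alpha\ge1$, let $12\alpha^2<n\le m^{1/7}$, and let $V=\lceil m^8/(3\alpha)\rceil$. Every deterministic truthful $\alpha$-approximate mechanism for $\mathcal D(n,m,V)$ communicates, in the worst case, at least*
$$\frac{\exp\big(m/(8n^6)\big)}{4\,m^{8n+10}}\quad\text{bits.}$$

Take $n=\lfloor12\alpha^2\rfloor+1$. For a small absolute constant $\kappa>0$ and every $\alpha\le\kappa(m/\log m)^{1/14}$, the bound is
$$2^{\Omega(m/\alpha^{12})}.$$
Thus polynomial communication forces ratio $\Omega((m/\log m)^{1/14})$, and ratio $m^{1/15}$ requires $2^{\Omega(m^{1/5})}$ bits. Our valuations belong to the class studied in [6], so this answers the second question of that paper.

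The following table shows what is possible on this domain. The upper bounds are proved in Section 7.

| Requirement | Approximation ratio |
|---|---|
| Deterministic, polynomial communication, no incentives | at most $2$ |
| Randomized, polynomial communication, universally truthful | $O((\log\log m)^2)$ |
| Deterministic, short bids, repeated with no-regret bidders | at most $4$ |
| **Deterministic, polynomial communication, truthful** | $m^{\Theta(1)}$ |

In particular, there is a polynomial gap between deterministic and randomized truthful mechanisms. Replacing truthfulness by learning, as proposed in [1], also provably gains a polynomial factor.

The proof does use bidder $0$. It does not settle the auction with only submodular bidders. Nor does it improve the worst-case bound for general valuations, where even non-truthful protocols lose about $\sqrt m$.

### Idea of the proof

Selling even one item to a submodular bidder destroys bidder $0$'s value. A good mechanism must therefore jump from serving no submodular bidder to serving many of them.

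We draw random, nearly additive valuations, give each bidder a scale parameter, and examine the first vector of scales at which anybody is served. This vector has two useful properties.

* Every winner with positive scale is almost indifferent to losing.
* Every winner can identify the vector from his own valuation and menus, since it is also the first vector at which *he* wins.

Low communication means that the relevant information in the menus has a short description. So one winner can predict another winner's indifference from a short summary of the latter's valuation. We add independent noise to every bundle. The prediction is then possible only if the second winner's bundle lies in a short list that does not depend on the first winner. Finally, we show that disjoint bundles with this property for every pair of winners have low welfare.

## 2. The model and a threshold theorem

Let $\mathcal V$ be the set of monotone submodular functions $v:2^M\to\mathbb R$ with $v(\emptyset)=0$ whose values are multiples of $2^{-m}$ in $[0,2^{2m}]$. Each value has $O(m)$ bits. A lower bound for $\mathcal V$ applies to every larger domain.

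A *mechanism* maps each valuation profile $v$ to disjoint bundles $S_i(v)$ and payments $p_i(v)$. It is *truthful* if
$$v_i(S_i(v))-p_i(v)\ \ge\ v_i(S_i(v_i',v_{-i}))-p_i(v_i',v_{-i})$$
for all $i$, $v$ and $v_i'$. It is *$\alpha$-approximate* if its welfare $\sum_i v_i(S_i(v))$ is always at least $\mathrm{OPT}(v)/\alpha$. We do not assume individual rationality or nonnegative payments.

As in [6], a mechanism *uses $C$ bits* if its bundles and payments are determined by the transcript of a deterministic blackboard protocol of length at most $C$. We take $C$ to be a positive integer. There are at most $2^C$ transcripts. We use the standard rectangle property: if $(v_i,v_{-i})$ and $(v_i',v_{-i}')$ produce the same transcript, then so does $(v_i,v_{-i}')$.

Our main technical result involves only submodular bidders.

**Theorem 2 (threshold theorem).** *Let $2\le n\le m^{1/7}$. Consider a deterministic truthful mechanism on $\mathcal V^n$ that uses $C$ bits. Put $\ell=4Cm^{8n+10}$, and suppose that*
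$$\ln\ell\le\frac{m}{8n^6}.\tag{1}$$
*Then at least one of the following holds.*

*(a) On some profile with optimal welfare at least $m^8/2$, the mechanism allocates no item.*

*(b) On some profile, the mechanism allocates at least one item and has welfare at most $4m^8/n$.*

**Proof of Theorem 1 from Theorem 2.** Suppose a truthful mechanism for $\mathcal D(n,m,V)$ uses fewer bits than claimed. Then (1) holds. Bidder $0$ has no private input, so ignoring his bundle and payment gives a truthful mechanism on $\mathcal V^n$. Apply Theorem 2 to it.

In case (a), the original mechanism has welfare at most $V<m^8/(2\alpha)\le\mathrm{OPT}/\alpha$.

In case (b), bidder $0$ does not receive $M$. The welfare is therefore at most
$$\frac{4m^8}{n}<\frac{m^8}{3\alpha^2}\le\frac V\alpha\le\frac{\mathrm{OPT}}\alpha.$$
In both cases the mechanism is not $\alpha$-approximate. ∎

Sections 3–6 prove Theorem 2. Fix a mechanism satisfying its hypotheses.

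## 3. Menus

Fix $i$ and $v_{-i}$. If some report $v_i\in\mathcal V$ gives bidder $i$ exactly the bundle $S$, define
$$P_i(S\mid v_{-i})=p_i(v_i,v_{-i})-p_i(0,v_{-i}),$$
where $0$ denotes the zero valuation. Otherwise put $P_i(S\mid v_{-i})=\infty$.

Truthfulness gives the following standard facts.

* The price is well defined, since two reports that obtain the same bundle must pay the same amount.
* Prices are nonnegative, by truthfulness for the zero valuation. The bundle given to the zero valuation has price $0$.
* The bundle $S_i(v)$ maximizes $v_i(S)-P_i(S\mid v_{-i})$.

For $0<\tau\le2^m$, define
$$D_{i,\tau}(v_{-i})=\{S:\ P_i(S'\mid v_{-i})<\tau\text{ for some }S'\supseteq S\}.$$
This family is closed under taking subsets and contains $\emptyset$. The next lemma is a version of Dobzinski's taxation argument [4].

**Lemma 3.** *For fixed $i$ and $\tau$, the family $D_{i,\tau}(v_{-i})$ takes at most $4^C$ values as $v_{-i}$ varies.*

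**Proof.** For a family $D\ni\emptyset$ closed under taking subsets, define
$$w_D(S)=\begin{cases}2^{2m}-2^{2m-|S|}&S\in D,\\ 2^{2m}&S\notin D.\end{cases}$$
The marginal value of a new item at $S$ is $0$ if $S\notin D$. It is $2^{2m-|S|-1}$ or $2^{2m-|S|}$ if $S\in D$. Marginal values are therefore nonnegative and do not increase as $S$ grows. Hence $w_D\in\mathcal V$.

Let $v'_{-i}$ be any profile of the other bidders, and let $D'=D_{i,\tau}(v'_{-i})$. We claim that
$$D'\not\subseteq D\iff\text{at }(w_D,v'_{-i}),\text{ bidder }i\text{ gets a bundle outside }D\text{ at a price below }\tau.\tag{2}$$
If the right side holds, that bundle belongs to $D'\setminus D$. Conversely, suppose $S\in D'\setminus D$. Some superset of $S$ has price below $\tau$, and this superset is also outside $D$. So the bundle that bidder $i$ gets has value minus price greater than $2^{2m}-\tau$. Every bundle in $D$ has value at most $2^{2m}-2^m\le2^{2m}-\tau$. His bundle is therefore outside $D$, and its price is below $\tau$. This proves (2).

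Given $v_{-i}$, let $D=D_{i,\tau}(v_{-i})$. Define the *signature* of $v_{-i}$ to be the pair of transcripts at $(w_D,v_{-i})$ and $(0,v_{-i})$. Suppose $v'_{-i}$, with family $D'$, has the same signature. By the rectangle property, $(w_D,v'_{-i})$ and $(w_D,v_{-i})$ have the same transcript. The payments at $(0,v'_{-i})$ and $(0,v_{-i})$ also agree. So the report $w_D$ gets the same bundle at the same price against both profiles.

By (2), the right side of (2) fails against $v_{-i}$. It therefore fails against $v'_{-i}$, which gives $D'\subseteq D$. By symmetry $D'=D$. There are at most $4^C$ signatures. ∎

## 4. The hard profiles

Put
$$Q=m^7,\qquad H=m^5,\qquad\Gamma=\{0,1,\dots,Q\}^n.$$
Then $|\Gamma|\le m^{8n}$.

Each bidder $i$ has random data $x_i=(T_i,\xi_i)$, with all of the following choices independent.

* The set $T_i$ contains each item with probability $1/n$.
* For each nonempty $S\subseteq M$, the noise $\xi_i(S)$ is geometric:
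$$\Pr[\xi_i(S)=r]=m^{-3}(1-m^{-3})^r,\qquad r=0,1,2,\dots\tag{3}$$

Bidder $i$ also has an offset $\zeta_i\in\{j2^{-m}:1\le j\le2^m\}$, to be fixed shortly. For $c\in\Gamma$, define the profile $v^c$ by $v_i^c(\emptyset)=0$ and, for $S\ne\emptyset$,
$$v_i^c(S)=c_i|S\cap T_i|+H|S|(2m-|S|)+\min\{\xi_i(S),H\}+\zeta_i.\tag{4}$$

These valuations are monotone and submodular. The second term has marginal values at least $H$ and second differences equal to $-2H$. The third term, taken to be $0$ at $\emptyset$, has values in $[0,H]$. Its marginal values are thus at least $-H$ and its second differences at most $2H$. So the sum of these two terms is monotone and submodular. The same is true of the first term and of $\zeta_i\mathbf 1[S\ne\emptyset]$.

We also have
$$c_i|S\cap T_i|\le v_i^c(S)\le c_i|S\cap T_i|+2Q.\tag{5}$$
For nonempty $S$, the value $v_i^c(S)$ belongs to
$$\Theta_i=\zeta_i+\{0,1,\dots,2m^8-1\}\subseteq(0,2^m].$$
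In particular, $v_i^c\in\mathcal V$.

**Active bidders.** Call bidder $i$ *active at $c$* if $v_i^c(S)>P_i(S\mid v_{-i}^c)$ for some $S$. Since valuations are monotone and prices are nonnegative,
$$i\text{ is active at }c\iff S\in D_{i,\,v_i^c(S)}(v_{-i}^c)\text{ for some }S\ne\emptyset.\tag{6}$$

Say that a *tie* occurs if, for some $i$ and some $c\in\Gamma$,
$$\max_{S\ne\emptyset}\big(v_i^c(S)-P_i(S\mid v_{-i}^c)\big)=0.$$
An active bidder always gets a nonempty bundle. For an inactive bidder, the maximum of value minus price is exactly $0$, so he can get a nonempty bundle only if a tie occurs. Thus, *if no tie occurs, the bidders who receive items are exactly the active bidders.*

Suppose for the moment that the offsets are independent and uniform. For fixed $i$ and $c$, and given everything except $\zeta_i$, at most one value of $\zeta_i$ makes the maximum above equal to zero. A tie therefore has probability at most $n|\Gamma|2^{-m}\le1/m$. By averaging, we can **fix the offsets** so that a tie has probability at most $1/m$ over $x=(x_1,\dots,x_n)$.

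Let $\mathcal E_1$ be the event that

* no tie occurs;
* $\xi_i(S)\le H$ for all $i$ and $S$; and
* $|T_1\cup\dots\cup T_n|\ge m/2$.

The second condition fails with probability at most $n2^me^{-m^2}\le1/m$. Items belong to the union independently, each with probability at least $1-1/e$. By Hoeffding's inequality, the third condition fails with probability at most $1/m$. Hence
$$\Pr[\neg\mathcal E_1]\le3/m.$$

**The first sale.** Order $\Gamma$ lexicographically. Let $c^*$ be the first point at which some bidder is active, if such a point exists. In that case define
$$S_i^*=S_i(v^{c^*}),\qquad W=\{i:\ i\text{ is active at }c^*\text{ and }c_i^*\ge1\}.$$
If there is no such point, put $W=\emptyset$.

Let $k\in W$. Lowering the $k$th coordinate of $c^*$ by one gives an earlier point of $\Gamma$, at which $k$ is inactive. This change leaves his menu unchanged and lowers each of his values by at most $m$. Therefore
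$$v_k^{c^*}(S)-P_k(S\mid v_{-k}^{c^*})\ \begin{cases}\le m&\text{for every }S,\\>0&\text{for }S=S_k^*.\end{cases}\tag{7}$$

## 5. The bundles of the first sale lie in short lists

The following lemma says that a short summary of a noise vector can predict near-equalities only at a few coordinates.

**Lemma 4.** *Let $\xi=(\xi_e)_{e\in E}$ be finitely many independent variables with distribution (3). Let $Y$ be a discrete random variable independent of $\xi$. Let $\sigma=\sigma(\xi)$ take at most $2^L$ values, where $L$ is a positive integer. Let $\theta_e(\sigma,Y)\in\mathbb R\cup\{\infty\}$ be thresholds.*

*Suppose that $s=s(\xi,Y)\in E\cup\{\bot\}$ satisfies, whenever $s\ne\bot$,*
$$\xi_s>\theta_s(\sigma,Y)\qquad\text{and}\qquad\xi_e\le\theta_e(\sigma,Y)+m\quad\text{for all }e\in E.$$
*Then there are lists $\mathcal L(\xi)\subseteq E$ of size at most $Lm^2$ such that*
$$\Pr[s\notin\mathcal L(\xi)\cup\{\bot\}]\le3/m^2.$$

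**Proof.** Put $\eta=m^{-2}$. For real $\theta$, the interval $(\theta,\theta+m]$ contains $m$ integers. Conditioned on $\xi_e>\theta$, each has probability at most $m^{-3}$, by memorylessness. Thus
$$\Pr[\xi_e\le\theta+m\mid\xi_e>\theta]\le\eta.\tag{8}$$

Define
$$\mathcal L(\xi)=\{e\in E:\Pr\nolimits_Y[s(\xi,Y)=e]\ge\eta/L\},\qquad\beta(\xi)=\Pr\nolimits_Y[s\notin\mathcal L(\xi)\cup\{\bot\}].$$
Then $|\mathcal L(\xi)|\le L/\eta=Lm^2$.

Take independent copies $Y_1,\dots,Y_L$ of $Y$, independent of $\xi$. Let $F$ be the event that $s(\xi,Y_1),\dots,s(\xi,Y_L)$ are distinct elements of $E$. We bound its probability in both directions.

First fix $\xi$. Given fewer than $L$ unlisted elements, the next draw is a different unlisted element with probability at least $\beta(\xi)-\eta$. Writing $z_+=\max\{z,0\}$, we obtain
$$\Pr[F]\ge\mathbb E\big[(\beta(\xi)-\eta)_+^L\big].\tag{9}$$

Now fix $Y_1,\dots,Y_L$ and a possible value $\sigma_0$ of $\sigma$. Put $\bar\theta_e=\min_j\theta_e(\sigma_0,Y_j)$. These are constants. If $F$ occurs and $\sigma(\xi)=\sigma_0$, then

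1. the set $J=\{e:\xi_e>\bar\theta_e\}$ has at least $L$ elements; and
2. $\xi_e\le\bar\theta_e+m$ for every $e\in J$.

We bound the probability of these two conditions under the unconditioned distribution of $\xi$. Given $J$, the coordinates of $\xi$ remain independent. By (8), the two conditions hold together with probability at most $\eta^L$. Summing over $\sigma_0$ gives $\Pr[F]\le(2\eta)^L$.

By (9) and Jensen's inequality, $\mathbb E[(\beta-\eta)_+]\le2\eta$. Hence $\mathbb E\beta\le3\eta$. ∎

**Lemma 5.** *For each ordered pair of distinct bidders $(k,a)$, there is a list $\mathcal L_{k,a}(x_{-a})$ of at most $\ell$ bundles, not depending on $x_a$, such that*
$$\Pr\big[a,k\in W,\ \ \max_S\xi_k(S)\le H,\ \ S_k^*\notin\mathcal L_{k,a}(x_{-a})\big]\le3/m^2.$$

**Proof.** Fix $T_k$ and all $x_i$ with $i\notin\{a,k\}$. We apply Lemma 4 with $E$ the set of nonempty bundles, $\xi=\xi_k$ and $Y=x_a$. Let
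$$\sigma=\big(D_{a,\tau}(v_{-a}^c)\big)_{c\in\Gamma,\ \tau\in\Theta_a}.$$
This is a function of $\xi_k$ alone. By Lemma 3, it takes at most $(4^C)^{2m^8|\Gamma|}\le2^L$ values, where $L=4Cm^{8n+8}$.

Let $\hat c$ be the first point at which bidder $a$ is active. By (6), the pair $(\sigma,x_a)$ determines whether $\hat c$ exists and what it is. The pair therefore also determines $v_{-k}^{\hat c}$, and hence bidder $k$'s menu at $\hat c$. So we may define
$$\theta_S(\sigma,x_a)=P_k(S\mid v_{-k}^{\hat c})-\hat c_k|S\cap T_k|-H|S|(2m-|S|)-\zeta_k.$$
If $\hat c$ does not exist, set all thresholds to $\infty$.

Put $s=S_k^*$ if $a,k\in W$ and $\max_S\xi_k(S)\le H$. Otherwise put $s=\bot$.

Suppose $s\ne\bot$. Bidder $a$ is active at $c^*$ and nobody is active earlier, so $\hat c=c^*$. By (4), for every nonempty $S$,
$$\xi_k(S)-\theta_S=v_k^{c^*}(S)-P_k(S\mid v_{-k}^{c^*}).$$
Thus (7) gives the hypothesis of Lemma 4.

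The resulting list has size at most $Lm^2=\ell$. It depends only on $\xi_k$ and the data we fixed, that is, on $x_{-a}$. Averaging over the fixed data completes the proof. ∎

Let $\mathcal E_2$ be the event that none of the failures in Lemma 5 occurs. Then $\Pr[\neg\mathcal E_2]\le3n^2/m^2$.

## 6. Short lists force low welfare

We first show that disjoint sets taken from two independent short lists can almost be separated by one of a small number of fixed cuts. The greedy sampling argument is in the style of sample compression.

**Lemma 6.** *Let $1\le t\le m$ and $\ell\ge5m^3$ be integers. Let $\mathcal A$ and $\mathcal B$ be independent random families, each consisting of at most $\ell$ subsets of $M$. There is a fixed nonempty family $\mathcal U$ of at most $\ell^{4t}$ subsets of $M$ with the following property. With probability at least $1-1/m$, for all disjoint $A\in\mathcal A$ and $B\in\mathcal B$, some $U\in\mathcal U$ satisfies*
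$$A\subseteq U\qquad\text{and}\qquad|B\cap U|\le m/t.$$

**Proof.** Put $\delta=1/(2\ell m)$ and $R=t/\delta^2$. Independently of $(\mathcal A,\mathcal B)$, draw $t$ batches, each consisting of $R$ independent copies of $\mathcal B$.

Fix $A\subseteq M$. Say that a set $B$ *extends* a set $Z$ if $B\cap A=\emptyset$ and $|B\setminus Z|>m/t$. Start with $Z=\emptyset$. At step $r=1,\dots,t$, look for a set extending $Z$ among the families of batch $r$. If there is one, add the first such set to $Z$. Otherwise stop.

The procedure must stop at one of these steps, because $t$ extensions would give $|Z|>m$. Call the final set $Z(A)$. It is disjoint from $A$.

Call $Z$ *bad* if $\mathcal B$ contains a set extending $Z$ with probability greater than $\delta$. Each batch is independent of the set built before it. So the procedure stops at a bad set with probability at most
$$t(1-\delta)^R\le\frac{t}{\delta R}=\delta.$$
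Consequently, over the batches and $\mathcal B$, the probability that $\mathcal B$ contains a set extending $Z(A)$ is at most $2\delta$.

Condition on $\mathcal A$ and take a union bound over its members. With probability at least $1-2\delta\ell=1-1/m$, all disjoint $A\in\mathcal A$ and $B\in\mathcal B$ satisfy $|B\setminus Z(A)|\le m/t$. By averaging, fix the batches so that this remains true over the choice of $(\mathcal A,\mathcal B)$.

Let $\mathcal U$ consist of the complements of all unions that use at most one set from each batch. It contains every set $M\setminus Z(A)$, and
$$|\mathcal U|\le(R\ell+1)^t\le(5m^3\ell^3)^t\le\ell^{4t}.\qquad∎$$

**Proof of Theorem 2.** Put $t=n^3$.

*Step 1: a cut for each pair of bidders.* Fix $a<k$ and condition on $y=(x_i)_{i\ne a,k}$. The list $\mathcal L_{a,k}(x_{-k})$ is then a function of $x_a$, and $\mathcal L_{k,a}(x_{-a})$ is a function of $x_k$. These two lists are independent, so Lemma 6 applies to them.

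Call the resulting family $\mathcal U_{a,k}(y)$, and let $\mathcal U_{k,a}(y)$ be the family of complements of its members. Neither family depends on $x_a$ or $x_k$. Let $\mathcal E_3$ be the event that the conclusion of Lemma 6 holds for every pair. Then $\Pr[\neg\mathcal E_3]\le n^2/m$.

*Step 2: the cuts cannot target $T_k$.* Let $\mathcal F_k$ consist of all intersections formed by choosing at most one set from $\mathcal U_{k,a}$ for each $a\ne k$. The empty intersection is $M$. This family depends only on $x_{-k}$, and
$$|\mathcal F_k|\le(\ell^{4t}+1)^{n-1}\le2^n\ell^{4t(n-1)}.$$

For a fixed set $U$,
$$\mathbb E\,e^{|U\cap T_k|}=\Big(1+\frac{e-1}{n}\Big)^{|U|}\le e^{2|U|/n}.$$
By Markov's inequality, the bound
$$|U\cap T_k|\le\frac{2|U|}{n}+4tn\ln\ell\tag{10}$$
fails with probability at most $\ell^{-4tn}$. Let $\mathcal E_4$ be the event that (10) holds for all $k$ and all $U\in\mathcal F_k$. Since $T_k$ is independent of $\mathcal F_k$,
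$$\Pr[\neg\mathcal E_4]\le n2^n\ell^{-4t}\le1/m.$$

*Step 3: choosing the profile.* The four failure probabilities sum to at most $4/m+3n^2/m^2+n^2/m<1$. Fix $x$ for which $\mathcal E_1,\dots,\mathcal E_4$ all hold.

Suppose $c^*$ does not exist. There is no tie, so no item is allocated at $c=(Q,\dots,Q)$. The optimal welfare there is at least $Q|T_1\cup\dots\cup T_n|\ge m^8/2$. This is case (a).

Now suppose $c^*$ exists. Some bidder is active at $c^*$, so some item is allocated. It remains to bound the welfare at $c^*$.

*Step 4: the welfare of the first sale.* Let $a<k$ belong to $W$. By $\mathcal E_1$ and $\mathcal E_2$, we have $S_a^*\in\mathcal L_{a,k}$ and $S_k^*\in\mathcal L_{k,a}$. These bundles are disjoint. By $\mathcal E_3$, there are complementary sets $U_{a,k}\in\mathcal U_{a,k}$ and $U_{k,a}\in\mathcal U_{k,a}$ with
$$S_a^*\subseteq U_{a,k},\qquad|S_k^*\setminus U_{k,a}|\le m/t.$$

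For $k\in W$, put
$$U_k=\bigcap_{a\in W\setminus\{k\}}U_{k,a}\ \in\ \mathcal F_k.$$
The sets $U_k$ are pairwise disjoint, and
$$\sum_{k\in W}|S_k^*\setminus U_k|\le\binom n2\frac mt\le\frac m{2n}.$$
Using (10) and then (1), we get
$$\sum_{k\in W}|S_k^*\cap T_k|\ \le\ \frac m{2n}+\sum_{k\in W}|U_k\cap T_k|\ \le\ \frac m{2n}+\frac{2m}n+4n^5\ln\ell\ \le\ \frac{3m}n.$$

A bidder $i\notin W$ either has $c_i^*=0$, or is inactive and receives nothing. By (5) and $2n^2\le m$, the welfare at $c^*$ is at most
$$Q\cdot\frac{3m}n+2Qn\le\frac{4m^8}n.$$
This is case (b). ∎

## 7. Upper bounds on the same domain

Let $O^*$ be the optimal welfare of bidders $1,\dots,n$ alone. In $\mathcal D(n,m,V)$ we have $\mathrm{OPT}=\max\{V,O^*\}$. Three upper bounds follow directly from known results.

**No incentives.** The greedy algorithm of Lehmann, Lehmann and Nisan [11] obtains welfare at least $O^*/2$ with polynomially many value queries. Take the better of its allocation and giving $M$ to bidder $0$. This is a deterministic 2-approximation.

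**Randomized truthful mechanisms.** Assadi, Kesselheim and Singla [12] give a universally truthful $O((\log\log m)^2)$-approximation for submodular bidders with polynomial communication. Rubinstein and Singla [13] recently improved the ratio to $O(\log\log m)$. Toss a fair coin between running such a mechanism and giving $M$ to bidder $0$ for free. This preserves universal truthfulness and loses at most a factor of two.

**Deterministic truthful mechanisms.** The $O(\sqrt{m/\log m})$-approximation of [3] maximizes welfare exactly over a fixed range of allocations, using polynomial communication. Add to this range the allocation that gives $M$ to bidder $0$, and charge VCG payments. Together with Theorem 1, this shows that the best deterministic truthful ratio is $m^{\Theta(1)}$.

### Bidders who learn

Finally, consider the model of [1]. A fixed auction is repeated, and bidders avoid dominated bids. A bidder has *average regret at most $\varepsilon$* if no fixed bid, used in every round, would have raised his average utility by more than $\varepsilon$.

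We use the following deterministic all-pay auction. It does not need to know $V$, and each bid contains at most $m+n$ numbers. For a vector $z$ indexed by items, write $z(A)=\sum_{j\in A}z_j$.

1. Bidder $0$ submits nonnegative numbers $(q_j)_{j\in M}$ and $(f_i)_{i=1}^n$, and pays their sum.
2. Simultaneously, each bidder $i\ge1$ submits a set $A_i$ and nonnegative bids $(b_{ij})_{j\in A_i}$, and pays $b_i(A_i)$.
3. If $b_i(A_i)\le q(A_i)+f_i$ for every $i\ge1$, bidder $0$ gets $M$. Otherwise, each item that received a bid in step 2 goes to a highest bidder for it, with ties broken by index.

A bid with $b_i(A_i)>v_i(A_i)$ always gives negative utility, so it is strictly dominated by the empty bid.

**Theorem 7.** *Suppose no bidder makes such a bid and every bidder has average regret at most $\varepsilon$. Then the average welfare is at least $\mathrm{OPT}/4-(n+1)\varepsilon$.*

**Proof.** Let $(O_1,\dots,O_n)$ be an allocation of welfare $O^*$. Order each $O_i$ arbitrarily, and let $a_j$ be the marginal value of $j\in O_i$ to bidder $i$ in this order. Put $a_j=0$ for unallocated items. Then $a(O_i)=v_i(O_i)$. By submodularity, $a(S)\le v_i(S)$ for every $S\subseteq O_i$.

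*Bidder $0$.* For every $i\ge1$ and $A\subseteq M$, optimality gives
$$v_i(A)+\sum_{k\ne i}a(O_k\setminus A)\le O^*.$$
Hence $v_i(A)\le v_i(O_i)+a(A)$. So the bid $q=a$, $f_i=v_i(O_i)$ would win $M$ in every round, at cost $2O^*$. The zero bid gives nonnegative utility. Bidder $0$'s average utility is therefore at least $(V-2O^*)_+-\varepsilon$.

*Bidders $i\ge1$.* We use the random deviation for all-pay auctions from Syrgkanis and Tardos [14]. Bidder $i$ draws $\rho$ uniformly from $[0,1]$ and bids $\rho a_j$ on each $j\in O_i$.

Fix a round. Let $h_j$ be the highest actual bid on $j$ in step 2, or $0$ if there is none. Let $r_i=q(O_i)+f_i$. The deviation wins $j\in O_i$ whenever $\rho a_j>h_j$ and $\rho a(O_i)>r_i$. Moreover,
$$a_j\Pr[\rho a_j\le h_j]\le h_j,\qquad a(O_i)\Pr[\rho a(O_i)\le r_i]\le r_i.$$
The deviation thus has expected value at least $a(O_i)-h(O_i)-r_i$ and expected payment $a(O_i)/2$.

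The sum $\sum_i(h(O_i)+r_i)$ is at most the revenue of the round. The regret bound holds for each fixed $\rho$, and hence also in expectation over $\rho$. So the average utilities of bidders $1,\dots,n$ and the average revenue sum to at least $O^*/2-n\varepsilon$.

Welfare is total utility plus revenue. Its average is therefore at least
$$\frac{O^*}2+(V-2O^*)_+-(n+1)\varepsilon\ \ge\ \frac{\max\{V,O^*\}}4-(n+1)\varepsilon.\qquad∎$$

Theorem 7 is a guarantee on the outcomes of learning. It makes no claim about the computation a bidder needs in order to achieve low regret.

## References

[1] B. Lucier. Beyond equilibria: mechanisms for repeated combinatorial auctions. ICS 2010. arXiv:0909.5677.

[2] C. Papadimitriou, M. Schapira, Y. Singer. On the hardness of being truthful. FOCS 2008.

[3] F. V. Qiu, S. M. Weinberg. Settling the communication complexity of VCG-based mechanisms for all approximation guarantees. STOC 2024. arXiv:2404.00831.

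[4] S. Dobzinski. Computational efficiency requires simple taxation. FOCS 2016.

[5] S. Assadi, H. Khandeparkar, R. R. Saxena, S. M. Weinberg. Separating the communication complexity of truthful and non-truthful combinatorial auctions. STOC 2020. arXiv:2011.07414.

[6] S. Ron, C. Thomas, S. M. Weinberg, Q. Zhang. Communication separations for truthful auctions: breaking the two-player barrier. FOCS 2024. arXiv:2409.08241.

[7] A. Daniely, M. Schapira, G. Shahaf. Inapproximability of truthful mechanisms via generalizations of the VC dimension. STOC 2015. arXiv:1412.6265.

[8] S. Dobzinski. An impossibility result for truthful combinatorial auctions with submodular valuations. STOC 2011. arXiv:1011.1830.

[9] S. Dobzinski, S. Ron, J. Vondrák. On the hardness of dominant strategy mechanism design. STOC 2022. arXiv:2206.00334.

[10] F. V. Qiu. The hardness of dominant strategy mechanism design, revisited. 2026. arXiv:2610.06773.

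[11] B. Lehmann, D. Lehmann, N. Nisan. Combinatorial auctions with decreasing marginal utilities. Games and Economic Behavior 55, 2006.

[12] S. Assadi, T. Kesselheim, S. Singla. Improved truthful mechanisms for subadditive combinatorial auctions: breaking the logarithmic barrier. SODA 2021.

[13] A. Rubinstein, S. Singla. Improved combinatorial auctions with and without samples. 2026. arXiv:2610.17517.

[14] V. Syrgkanis, É. Tardos. Composable and efficient mechanisms. STOC 2013.
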